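\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
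\newcommand{\cW}{\mathcal W}
\newcommand{\rH}{\mathrm H}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Tr}{Tr}

\title[Twisted multiplicative functions and sums of products]
{Twisted multiplicative functions and sums of products over arbitrary varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a vanishing theorem for the external product of $n$ copies of an
irreducible $\ell$-adic sheaf with infinite monodromy, restricted to an
arbitrary variety of dimension $d>n/2$. For sums of products of Kloosterman
sums it gives the bound $O(q^{(4d+n)/6})$, and this exponent is optimal.
We use the theorem to answer a question of Kowalski--Soundararajan over
$\bbF_q[t]$, for $q$ odd, large and fixed: the twisted multiplicative
function attached to an irreducible family of exponential sums with infinite
monodromy has a power saving when summed over the modulus. We obtain the same
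saving over prime moduli, and estimates of Sato--Tate type on arbitrary
algebraic sets of more than half the dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\in\bbZ[x]$ be non-constant. For a squarefree integer $c$ and an integer
$a$ prime to $c$, put
\[
 W_f(a;c)=\frac1{\sqrt c}\sum_{x \bmod c}\exp\bigl(2\pi i\,af(x)/c\bigr),
\]
and put $W_f(a;c)=0$ for all other pairs. These sums are bounded at primes, by
Weil's theorem. They are also \textit{twisted multiplicative}: for coprime
$c_1,c_2$,
\begin{equation}\label{eq:twisted}
 W_f(a;c_1c_2)=W_f(ac_2^{-1};c_1)\,W_f(ac_1^{-1};c_2).
\end{equation}
This relation does not give an Euler product, and averages over $c$ are poorly
understood. The following estimate refines work of Hooley \cite{Hoo64} and
Fouvry--Michel \cite{FM03}.

\begin{thm}[{Kowalski--Soundararajan \cite[Theorem 1.1]{KS21}}]\label{thm:KS}
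Suppose that $f$ has degree at least $3$ and is not a composition of two
polynomials of degree at least $2$. Then there is $\gamma>0$ such that
\[
 \sum_{c\le X}|W_f(a;c)|\ll X(\log X)^{-\gamma}.
\]
\end{thm}

Theorem \ref{thm:KS} is proved by combining sieve bounds with the distribution
of $W_f(a;p)$ as $a$ varies, and the method does not detect oscillation in $c$.
Without absolute values one expects to save a power of $X$; see the
conjectures of Patterson \cite{Pat03}. This is known in special cases where
the spectral theory of automorphic forms applies, notably for Kloosterman sums
(\cite{Kuz80}, and \cite{CPS90} over function fields) and for cubic sums
\cite{LP02}. Kowalski and Soundararajan \cite[\S1.4]{KS21} ask for general
conditions on a twisted multiplicative function, bounded at primes, under
which its sum over the modulus has a power saving.

We answer this question over $\bbF_q[t]$, with $q$ odd and large, for the
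functions attached to families of exponential sums. It suffices that the
geometric monodromy of the family be irreducible and infinite. We prove nothing
over $\bbZ$.

\subsection{Sums of products}
Over $\bbF_q[t]$, a modulus $c$ with roots $x_1,\dots,x_n$ contributes a product
of values of a fixed trace function at the points $a(x_j)/c'(x_j)$. The sum over
$c$ is therefore a sum of products of trace functions over an $n$-dimensional
variety. The general tool for such sums is the Goursat--Kolchin--Ribet criterion
(\cite[\S1.8]{Kat90}, \cite{FKM15}), which kills the top cohomology group and
saves $q^{1/2}$. But our bounds for the number of Frobenius eigenvalues grow
exponentially with $n$. To work with fixed $q$ we therefore need, as in
\cite{Saw21}, to kill a number of cohomology groups proportional to $n$.

The vanishing theorems of this strength that we know use the geometry of the
particular variety, such as the dimension of a singular locus
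\cite{Kat99,Saw21} or the structure of a short interval \cite{SS25}. Ours uses
only dimensions, and its proof has two steps. First, Artin vanishing shows that
a cohomology class of high degree forces a constant constituent in the direct
image along a coordinate projection with small fibres. Second, such a
constituent places a large external power of the given sheaf inside the
cohomology of these fibres, which is incompatible with the $p$-adic valuations
of Frobenius eigenvalues. The second step is an arithmetic counterpart of the
comparison of Hodge types in Nori's connectivity theorem \cite{Nor93}.

\subsubsection{Prime moduli}
Katz's horizontal Sato--Tate conjecture (see the introduction to \cite{Kat88})
predicts the distribution of Kloosterman sums to a varying prime modulus, and
there are analogous predictions for other exponential sums. One function field
version is proved in \cite{CL03,FLLX}. There the trace function is evaluated at
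$a(x)$, where $x$ is a root of the prime $P$, so the sums are Frobenius traces of
a single sheaf on a curve. The sums satisfying \eqref{eq:twisted} involve
$a(x)/P'(x)$ instead, and those results do not apply to them. We determine each
of their moments when $q$ is large in terms of the order of the moment.

\subsubsection{Conventions}
We write $k=\bbF_q$, of characteristic $p$, and $E$ for a finite extension of
$k$. Schemes are separated and of finite type. We fix a prime $\ell\ne p$ and an
isomorphism $\Ql\simeq\bbC$. A sheaf is a constructible $\Ql$-sheaf, the functors
$g_*$ and $g_!$ are derived, and cohomology is taken over $\bar k$. Frobenius
means geometric Frobenius, and $t_\cF(E,y)$ is its trace on $\cF$ at an
$E$-point $y$. We put $\psi_E(u)=\exp(2\pi i\Tr_{E/\bbF_p}(u)/p)$ and
$\psi=\psi_k$, and we write $\cL_\psi$ for the Artin--Schreier sheaf. The
$t$-structure is the middle perverse one. Moduli and primes of $k[t]$ are monic,
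and $\mu$ and $\Lambda$ are the M\"obius and von Mangoldt functions, with
$\Lambda(P)=\deg P$.

\section{Summary of results}

Let $v$ be a real-valued valuation of the field $\Ql$ with $v(p)=1$. The
\textit{slopes} of a sheaf are the numbers $v(\gamma)/v(|E|)$, where $\gamma$
runs through the eigenvalues of Frobenius at all $E$-points, for all $E$. We
write $\lambda_v(\cF)$ for the length of the smallest closed interval containing
the slopes of $\cF$. We say that $\cF$ has \textit{level at least} $\lambda$ if
$\lambda_v(\cF)\ge\lambda$ for some $v$. This notion is unchanged by constant
twists and by finite extensions of $k$. Throughout we put
\begin{equation}\label{eq:delta}
 \delta=\frac{\lambda}{2+4\lambda}.
\end{equation}

\subsection{A vanishing theorem}
Let $U\subseteq\bbA^1_k$ be a dense open subset and let $\cF$ be a geometrically
irreducible lisse sheaf on $U$. If its geometric monodromy group is infinite,
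then it has positive level (Lemma \ref{lem:level}). The following theorem is
proved in \S\ref{sec:vanishing}.

\begin{thm}\label{thm:vanishing}
Suppose that $\cF$ has level at least $\lambda>0$. Let $X$ be a $k$-scheme of
dimension at most $d$, and let $y\colon X\to U^n$ be a morphism with fibres of
dimension at most $e$. Let $\cW$ be a sheaf on $X$ whose Frobenius eigenvalues
are roots of unity. Then
\[
 \rH^i_c\bigl(X,\cW\otimes y^*\cF^{\boxtimes n}\bigr)=0
 \qquad\text{for } i>2d-2\delta\,(2d-2e-n).
\]
\end{thm}

For example, let $\Kl(y)=|E|^{-1/2}\sum_{u\in E^\times}\psi_E(u+y/u)$. The
Kloosterman sheaf has level at least $1$. So for any quasi-finite
$y\colon X\to\bbG_m^n$, Deligne's theorem on weights gives, as $E$ varies,
\begin{equation}\label{eq:Kl}
 \sum_{x\in X(E)}\Kl(y_1(x))\cdots\Kl(y_n(x))=O\bigl(|E|^{(4d+n)/6}\bigr).
\end{equation}
This exponent is attained whenever $n/2\le d\le n$ and $3$ divides $2d-n$
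(Proposition \ref{prop:sharp}).

\subsection{Power savings for twisted multiplicative functions}

\begin{defn}\label{def:family}
A \textit{family of exponential sums} is a lisse sheaf $\cF$, pure of weight
zero, on $U=\{\Delta\ne0\}\subseteq\bbA^1$, where $0\ne\Delta\in k[y]$, with the
following property. There are a closed subscheme $V\subseteq\bbA^1\times\bbA^N$,
a polynomial $F$ and an integer $w$ such that
\[
 t_\cF(E,y)=(-1)^w|E|^{-w/2}\sum_{x:\,(y,x)\in V(E)}\psi_E(F(y,x))
\]
for all $E$ and all $y\in U(E)$. The family has \textit{complexity at most} $D$
if $N$, the rank of $\cF$, the number and degrees of the equations of $V$, and
the degrees of $F$ and $\Delta$ are all at most $D$.
\end{defn}

For squarefree $c\in k[t]$ and $\rho\in k[t]/c$ we put
\[
 T(c,\rho)=\prod_{P\mid c}t_\cF\bigl(k[t]/P,\ \rho\bmod P\bigr)
\]
if $\Delta(\rho)$ is a unit, and $T(c,\rho)=0$ otherwise. Since
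$(c_1c_2)'\equiv c_1'c_2 \pmod{c_1}$, the function $(a,c)\mapsto T(c,a/c')$
satisfies \eqref{eq:twisted}. At primes it is bounded by the rank of $\cF$.

\begin{thm}\label{thm:twisted}
Let $\cF$ be a geometrically irreducible family of exponential sums, of
complexity at most $D$ and level at least $\lambda>0$. Let $r\ge1$ with
$p\nmid 2r$, let $0\ne a\in k[t]$, and let $\phi$ be one of $1,\mu,\Lambda$. Then
for all $n\ge1$,
\[
 \Bigl|\sum_{\substack{\deg c=n\\ c\ \mathrm{squarefree}}}
 \phi(c)\,T\bigl(c,a/(c')^{r}\bigr)\Bigr|
 \le C^n q^{\,n-\delta((1-2/p)n-2\deg a-4)},
\]
where $C$ depends only on $D$ and $r$.
\end{thm}

Neither $C$ nor $\delta$ changes when $k$ is enlarged. Hence, in odd
characteristic, every geometrically irreducible family with infinite geometric
monodromy group has a power saving over all sufficiently large finite extensions
of its field of definition.

\subsubsection{The classical sums}
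For $u\in k(t)$, let $\be(u)$ be $\psi$ of the coefficient of $t^{-1}$ in the
expansion of $u$ at infinity. For squarefree $c$ of degree $n$ prime to $a$, put
\begin{align*}
 W_f(a;c)&=q^{-n/2}\sum_{x\bmod c}\be\bigl(af(x)/c\bigr),\\
 \Kl_r(a;c)&=q^{-n(r-1)/2}\sum_{x_1\cdots x_r\equiv a\bmod c}
 \be\bigl((x_1+\dots+x_r)/c\bigr),
\end{align*}
and let both be zero for other $c$. For these sums we bound the level
uniformly in $p$, so that prime fields are allowed.

\begin{cor}\label{cor:classical}
Let $0\ne a\in k[t]$ and let $\phi$ be one of $1,\mu,\Lambda$.
\begin{enumerate}[(a)]
\item Let $f\in\bbZ[x]$ have degree at least $3$, and suppose that
$(f(x_1)-f(x_2))/(x_1-x_2)$ is absolutely irreducible. If $p\ge p_0(f)$, then
\[
 \Bigl|\sum_{\deg c=n}\phi(c)W_f(a;c)\Bigr|\le q^{12n/13+(\deg a+2)/6}.
\]
\item Let $r\ge2$. If $p\nmid 2r$ and $q\ge q_0(r)$, then
\[
 \Bigl|\sum_{\deg c=n}\phi(c)\Kl_r(a;c)\Bigr|\le q^{18n/19+(\deg a+2)/3}.
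\]
\end{enumerate}
\end{cor}

By a theorem of Fried, recalled in \cite[\S3]{KS21}, the hypothesis in (a) holds
for every polynomial in Theorem \ref{thm:KS} which is not linearly equivalent to
a Dickson polynomial of prime degree.

\subsection{Applications to equidistribution}
We call a family \textit{connected} if its arithmetic and geometric monodromy
groups are one and the same connected group $G$. We then write $M_{s,s'}$ for the
mean of $\Tr(g)^s\,\overline{\Tr(g)}^{\,s'}$ over a maximal compact subgroup of
$G$. By Lemma \ref{lem:level} there is $\lambda>0$ such that
\begin{equation}\label{eq:uniform}
 \text{every non-trivial irreducible representation of $G$ has level
 at least $\lambda$,}
\end{equation}
where a representation is identified with the sheaf that it defines on $U$.

\begin{thm}\label{thm:moments}
Let $\cF$ be a connected family on $\bbG_m$ of complexity at most $D$, and let
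$\lambda$ satisfy \eqref{eq:uniform}. For $r$ and $a$ as in Theorem
\ref{thm:twisted}, put $T_P=T(P,a/(P')^r)$. Then
\[
 \Bigl|\frac n{q^n}\sum_{\deg P=n,\ P\nmid a}
 \bigl(T_P^{\,s}\,\overline{T_P}^{\,s'}-M_{s,s'}\bigr)\Bigr|
 \le C^nq^{-\delta((1-2/p)n-2\deg a-4)},
\]
where $C$ depends only on $D$, $r$ and $s+s'$. For $r\ge2$ this applies to
$T_P=(-1)^{r-1}\Kl_r(a;P)$, with $\delta=1/6$, and with $G=\mathrm{Sp}_r$ for
even $r$ and $G=\mathrm{SL}_r$ for odd $r$.
\end{thm}

For a given $q$, Theorem \ref{thm:moments} determines only finitely many limiting
moments. It therefore does not prove the horizontal Sato--Tate law over any one
field.

Our last result extends the P\'olya--Vinogradov range from intervals to arbitrary
algebraic sets.

\begin{thm}\label{thm:sets}
Let $Y\subseteq\bbA^n_k$ have dimension $d$ and be defined by at most $Dn$
equations of degree at most $D$. Let $Q$ be a polynomial on $\bbA^n$ of degree at
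most $D$.
\begin{enumerate}[(a)]
\item Identify $k^n$ with $\bbF_{q^n}$ by any basis. For $\cF$ as in Theorem
\ref{thm:twisted},
\[
 \Bigl|\sum_{y\in Y(k)\cap U(\bbF_{q^n})}t_\cF(\bbF_{q^n},y)\,\psi(Q(y))\Bigr|
 \le C(D)^n\,q^{\,d-\delta(2d-n)}.
\]
\item Identify $k^n$ with the monic polynomials of degree $n$. Consider a
Weierstrass equation over $k[t]$ with coefficients of degree at most $D$,
discriminant $\Delta\ne0$ and non-constant $j$-invariant. Let $\theta_P$ be its
Frobenius angle at a prime $P\nmid\Delta$. Then for $s\ge1$,
\[
 \Bigl|\sum_{P\in Y(k),\ P\nmid\Delta}
 \frac{\sin((s+1)\theta_P)}{\sin\theta_P}\,\psi(Q(P))\Bigr|
 \le C(D,s)^n\,q^{(4d+n)/6}.
\]
\end{enumerate}
\end{thm}

If $d\ge(1/2+\varepsilon)n$ and $q$ is large, both bounds save a power of $q^d$.
We do not address the number of primes in $Y(k)$.

\subsection{Leitfaden}
\[
\begin{tikzcd}[column sep=small, row sep=normal]
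\text{Lemma \ref{lem:exact}}\ar[r]
 &\text{Proposition \ref{prop:criterion}}\ar[d]& \\
\text{Lemma \ref{lem:slopes}}\ar[r]
 &\text{Theorem \ref{thm:vanishing}}\ar[d]& \\
 &\text{Proposition \ref{prop:master}}\ar[r]\ar[d]
 &\text{Theorem \ref{thm:sets}}\\
\text{Lemma \ref{lem:fibres}}\ar[r]
 &\text{Theorems \ref{thm:twisted}, \ref{thm:moments}}\ar[r]
 &\text{Corollary \ref{cor:classical}}
\end{tikzcd}
\]

\section{Preliminary results}

We first state the general theorems that we use. We then prove the facts about
slopes needed in \S\ref{sec:vanishing}.

\subsection{Results from the literature}

\begin{thm}\label{thm:quoted}\leavevmode
\begin{enumerate}[(a)]
\item \textup{(Artin, \cite[4.1.1]{BBDG18})} If $g$ is affine, then $g_*$ is
right $t$-exact.
\item \textup{(Deligne, \cite[3.3.1, 3.4.1, 1.3.9]{Del80})} If $\cG$ is pure of
weight zero, the eigenvalues of Frobenius on $\rH^i_c(X,\cG)$ have absolute value
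at most $q^{i/2}$. If moreover $\cG$ is lisse on a smooth geometrically connected
curve, the identity component of its geometric monodromy group is semisimple.
\item \textup{(Lafforgue, \cite[Th\'eor\`eme VII.6]{Laf02})} Let $\cG$ be an
irreducible lisse sheaf on a smooth curve over $k$, with determinant of finite
order. Its characteristic polynomials of Frobenius have coefficients in a fixed
number field. Their roots have absolute value $1$ at every place not above $p$,
and the slopes of $\cG$ are bounded in terms of its rank.
\item \textup{(Katz, \cite[Theorem 12]{Kat01}, refining \cite{Bom78})} Let
$Y\subseteq\bbA^N$ be defined by $N'$ equations, and suppose that these
equations and the polynomial $R$ have degree at most $B$. Then
\[
 \sum_i\dim\rH^i_c(Y,R^*\cL_\psi)\le C(B)^{N+N'}.
\]
\end{enumerate}
\end{thm}

\subsection{Slopes of cohomology}
Fix $v$. The next two lemmas are variants of Deligne's integrality theorem
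(\cite{Del73}, \cite[3.3.8]{Del80}). We include proofs because we need them for a
single valuation and with real bounds. Slopes of a Galois module of a finite
field are defined as for sheaves.

\begin{lem}\label{lem:curve}
Let $\cG$ be a lisse sheaf on a smooth affine curve $S$, with slopes in
$[\alpha,\beta]$.
\begin{enumerate}[(a)]
\item If $I_x$ is the inertia group at a point at infinity, the slopes of the
invariants $\cG^{I_x}$ and of the coinvariants $\cG_{I_x}$ lie in
$[\alpha,\beta]$.
\item The slopes of $\rH^*_c(S,\cG)$ lie in $[\alpha,\beta+1]$.
\end{enumerate}
\end{lem}

\begin{proof}
After enlarging $k$, we may assume that $S$ is geometrically connected, has a
rational point, and has rational points at infinity. Then $\rH^0(S,\cG)$ is a
submodule of a stalk and $\rH^2_c(S,\cG)(1)$ is a quotient of one, so both have
slopes in $[\alpha,\beta]$. Also $\rH^0_c=0$. The trace formula reads
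\[
 \det(1-z\,\mathrm{Frob}\mid\rH^1_c)
 =\det(1-z\,\mathrm{Frob}\mid\rH^2_c)
 \prod_{x\in|S|}\det(1-z^{\deg x}\mathrm{Frob}_x\mid\cG)^{-1}.
\]
On the right the coefficient of $z^m$ has valuation at least $m\alpha v(q)$. By
the theory of Newton polygons, $\rH^1_c$ has slopes at least $\alpha$.

Let $\bar\cG$ be the underived direct image of $\cG$ on the smooth
compactification $\bar S$. There is an exact sequence
\begin{equation}\label{eq:boundary}
 \rH^0(S,\cG)\to\bigoplus_{x\in\bar S\setminus S}\cG^{I_x}
 \to\rH^1_c(S,\cG)\to\rH^1(\bar S,\bar\cG)\to0 .
\end{equation}
So $\cG^{I_x}$ has slopes at least $\alpha$. By the local monodromy theorem
\cite[1.6.14, 1.7.2]{Del80}, the eigenvalues on $\cG^{I_x}$ and on $\cG_{I_x}$
can be paired so that
\begin{equation}\label{eq:jordan}
 \text{a unipotent Jordan block of size $m+1$ contributes $\gamma$ and
 $q^m\gamma$,}
\end{equation}
respectively. Hence $\cG_{I_x}$ also has slopes at least $\alpha$. Applying these
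lower bounds to $\cG^\vee$ and dualizing proves (a).

Finally, $\rH^1(\bar S,\bar\cG)$ is dual to a quotient of
$\rH^1_c(S,\cG^\vee)(1)$, so its slopes are at most $\beta+1$. Together with (a)
and \eqref{eq:boundary}, this proves (b).
\end{proof}

\begin{lem}\label{lem:slopes}\leavevmode
\begin{enumerate}[(a)]
\item If $\dim X\le d$ and $\cG$ is a sheaf on $X$ with slopes in
$[\alpha,\beta]$, then the slopes of $\rH^*_c(X,\cG)$ lie in $[\alpha,\beta+d]$.
\item Let $\cG$ be a lisse sheaf on an open subset of $\bbA^m$. If its slopes on
a dense open subset $\Omega$ lie in $[\alpha,\beta]$, then so do all its slopes.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is clear for $d=0$, and for $d=1$ it follows from Lemma \ref{lem:curve}
by excision. In general, excision lets us assume that $X$ is affine. By Noether
normalization there is $g\colon X\to\bbA^{d-1}$ with fibres of dimension at most
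one. By proper base change the sheaves $R^ig_!\cG$ have slopes in
$[\alpha,\beta+1]$. We conclude by the Leray spectral sequence and induction on
$d$.

For (b), take a line through the given point which meets $\Omega$, enlarging $k$
if necessary, and apply Lemma \ref{lem:curve}(a) to its intersection with
$\Omega$.
\end{proof}

\subsection{Criteria for positive level}
Part (b) below is a form of the criterion for finite monodromy in
\cite[\S8.14]{Kat90}.

\begin{lem}\label{lem:level}
In \textup{(a)--(c)}, let $\cF$ be a geometrically irreducible lisse sheaf on $U$.
\begin{enumerate}[(a)]
\item For every $v$, the number $\lambda_v(\cF)$ is finite.
\item If the geometric monodromy group is infinite, then $\lambda_v(\cF)>0$ for
some $v$.
\item If some inertia group acts unipotently, with a Jordan block of size $m+1$,
then $\cF$ has level at least $m$.
\item Every connected family satisfies \eqref{eq:uniform} for some $\lambda>0$.
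\end{enumerate}
\end{lem}

\begin{proof}
After a constant twist, $\det\cF$ has finite order \cite[1.3.4]{Del80}. Then (a)
follows from Theorem \ref{thm:quoted}(c).

For (b), suppose that $\lambda_v(\cF)=0$ for all $v$. The slopes at a point sum to
zero, so they all vanish. Every $p$-adic valuation of $\overline{\mathbb Q}$
extends to a real-valued valuation of $\Ql$. So by Theorem \ref{thm:quoted}(c)
the Frobenius eigenvalues have absolute value $1$ at all places, and have bounded
degree over $\mathbb Q$. They are therefore roots of unity of order dividing a
fixed integer $N$. By Chebotarev's theorem, $g^N$ is unipotent for every $g$ in
the arithmetic monodromy group. This group is reductive, as it acts irreducibly,
and it contains no non-trivial torus. Hence it is finite, which proves (b).

Part (c) follows from Lemma \ref{lem:curve}(a) and \eqref{eq:jordan}.

In (d), the group $G$ is semisimple by Theorem \ref{thm:quoted}(b). Each simple
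factor $\mathfrak g_i$ of its Lie algebra has positive level, by (b). If $\tau$ is
a non-trivial irreducible representation, then some $\mathfrak g_i$ embeds in
$\tau\otimes\tau^\vee$. Thus $2\lambda_v(\tau)\ge\lambda_v(\mathfrak g_i)$ for
every $v$.
\end{proof}

\section{Constant constituents of direct images}

In this section we work over $\bar k$ and omit Tate twists. Let
$\jmath\colon\bbG_m\hookrightarrow\bbA^1$, put $\cC=\jmath_*\Ql[1]$, and let
$\delta_0$ be the skyscraper sheaf at the origin. There is a triangle
\begin{equation}\label{eq:triangle}
 \Ql[1]\longrightarrow\cC\longrightarrow\delta_0\xrightarrow{\ +1\ }.
\end{equation}

\subsection{Right $t$-exactness of a convolution}
Let $S$ be a scheme. For a complex $K$ on $S\times\bbA^1$, put
$\cR(K)=(\mathrm{id}_S\times\mathrm{sum})_!(K\boxtimes\cC)$. The next lemma is the
one-dimensional case of the $t$-exactness of a Radon transform over a base,
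proved by Rai--Shuddhodan \cite[Corollary 5.4.1]{RS23}. Arguments of this kind go
back to Beilinson \cite{Bei87}; see also \cite[\S2.6]{Kat96}. We recall the proof.

\begin{lem}\label{lem:exact}
The functor $\cR$ is right $t$-exact.
\end{lem}

\begin{proof}
Let $K\in{}^pD^{\le0}$. On $\bbA^1\times\bbA^1$ use the first coordinate $y$ and
the sum $s$. Consider the open immersions
\[
\begin{tikzcd}
 \{y\ne s,\ y\ne\infty\}\ar[r,"h"]\ar[d,"u'"']
   &S\times\bbA^1_y\times\bbA^1_s\ar[d,"u"]\\
 \{y\ne s\}\ar[r,"\bar h"]&S\times\bbP^1_y\times\bbA^1_s ,
\end{tikzcd}
\]
and let $\pi$ be the projection from the lower right corner to $S\times\bbA^1_s$.
Let $M$ be the pull-back of $K[1]$ to the upper left corner. It lies in
${}^pD^{\le0}$, and hence so does $u'_!M$. By the K\"unneth formula
\cite[4.2.7]{BBDG18} we have $K\boxtimes\cC=h_*M$. The divisors $\{y=s\}$ and
$\{y=\infty\}$ are disjoint, so $u_!h_*M=\bar h_*u'_!M$. As $\pi$ is proper,
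\[
 \cR(K)=\pi_*u_!h_*M=(\pi\bar h)_*u'_!M .
\]
The morphism $\pi\bar h$ is affine, since $1/(y-s)$ is a coordinate on its
fibres. The lemma now follows from Theorem \ref{thm:quoted}(a).
\end{proof}

\subsection{A criterion for vanishing}
For $J\subseteq\{1,\dots,n\}$, let $\pi_J\colon\bbA^n\to\bbA^J$ be the projection.
We say that a complex on $\bbA^J$ \textit{has a constant constituent} if the
trivial representation is a subquotient of the generic stalk of one of its
cohomology sheaves. Here the generic stalk is viewed as a representation of the
Galois group of $\bar k(\bbA^J)$. Complexes without constant constituents are
stable under shifts and cones. They are also stable under $\pi_J^*$, because
$\pi_J$ induces a surjection of these Galois groups.

\begin{prop}\label{prop:criterion}
Let $K\in{}^pD^{\le0}(\bbA^n)$ and suppose that $\rH^m_c(\bbA^n,K)\ne0$. Then
$\pi_{J!}K$ has a constant constituent for some $J$ with $|J|\ge m$.
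\end{prop}

\begin{proof}
Suppose that there is no such $J$. Write $K*L=\mathrm{sum}_!(K\boxtimes L)$ for
convolution on $\bbA^n$. For $I\subseteq\{1,\dots,n\}$, let $\cC_I$ be the
external product with factor $\cC$ at the places in $I$ and $\delta_0$ at the
other places. We make two observations.
\begin{enumerate}[(i)]
\item The complex $K*\cC_I$ is obtained from $K$ by applying $\cR$ in each
variable of $I$. By Lemma \ref{lem:exact} it lies in ${}^pD^{\le0}$, so its
generic stalk vanishes in degrees greater than $-n$.
\item By \eqref{eq:triangle}, $\cC_I$ is a successive extension of shifts of the
constant sheaves on the coordinate subspaces $\bbA^{I'}$ with $I'\subseteq I$.
The convolution of $K$ with such a sheaf is $\pi_J^*\pi_{J!}K$, where $J$ is the
complement of $I'$. So $K*\cC_I$ has no constant constituent if $|I|\le n-m$.
\end{enumerate}

Rotating \eqref{eq:triangle} exhibits $\Ql[1]$ as an extension of $\cC$ by
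$\delta_0[-1]$. Hence $K*\Ql[n]$ is a successive extension of the complexes
$(K*\cC_I)[\,|I|-n\,]$. Consider generic stalks in degree $m-n$. The term indexed
by $I$ contributes the generic stalk of $K*\cC_I$ in degree $m+|I|-2n$. This is
zero if $|I|>n-m$, by (i). It has no trivial subquotient if $|I|\le n-m$, by (ii).

On the other hand, $K*\Ql[n]$ is the constant complex
$R\Gamma_c(\bbA^n,K)[n]$. Its generic stalk in degree $m-n$ is the non-zero
trivial representation $\rH^m_c(\bbA^n,K)$. This is a contradiction.
\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

We now combine Proposition \ref{prop:criterion} with Lemma \ref{lem:slopes}, and
then show that the result cannot be improved in general.

\subsection{Proof of Theorem \ref{thm:vanishing}}

\begin{proof}
There is nothing to prove if $2d-2e-n\le0$. Otherwise the assertion becomes
stronger as $\lambda$ grows. By Lemma \ref{lem:level}(a) we may therefore fix $v$
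and assume that $\lambda=\lambda_v(\cF)$. Put
$\cV=\cW\otimes y^*\cF^{\boxtimes n}$.

\smallskip
\textit{Case: $e=0$.}\newline
Suppose that $\rH^i_c(X,\cV)\ne0$. Regard $y$ as a map to $\bbA^n$. It is
quasi-finite, so $y_!\cV$ is a sheaf whose support has dimension at most $d$.
Thus $K=y_!\cV[d]$ lies in ${}^pD^{\le0}$, and $\rH^{i-d}_c(\bbA^n,K)\ne0$. By
Proposition \ref{prop:criterion} there is a set $J$, of cardinality $m\ge i-d$,
such that $y_{J!}\cV$ has a constant constituent, where $y_J=\pi_J\circ y$.

On $U^J$ the projection formula gives
\[
 y_{J!}\cV=\cG\otimes y_{J!}\cV',\qquad
 \cG=\cF^{\boxtimes J},\qquad
 \cV'=\cW\otimes\bigotimes_{j\notin J}y_j^*\cF .
\]
Choose a dense open $\Omega\subseteq U^J$, defined over $k$, over which the
cohomology sheaves of $y_{J!}\cV'$ are lisse and the fibres of $y_J$ have
dimension at most $d-m$. The slopes of $\cV'$ lie in an interval of length
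$(n-m)\lambda$. By Lemma \ref{lem:slopes}(a), the slopes of these cohomology
sheaves on $\Omega$ lie in an interval of length
\[
 L=(n-m)\lambda+d-m .
\]

One of the cohomology sheaves has an arithmetically irreducible subquotient $\cH$
such that $\cG\otimes\cH$ has a geometrically trivial subquotient. The sheaf $\cH$
is geometrically semisimple by Clifford's theorem, and $\cG$ is geometrically
irreducible on $\Omega$. In characteristic zero a tensor product of semisimple
representations is semisimple. So the trivial subquotient is a direct summand,
and there is a non-zero geometric homomorphism $\cG^\vee\to\cH$. An eigenvector of
Frobenius in the space of such homomorphisms embeds a constant twist of
$\cG^\vee$ in $\cH$.

It follows that the slopes of $\cG$ on $\Omega$ lie in an interval of length $L$.
By Lemma \ref{lem:slopes}(b), the same holds on all of $U^J$. But if $\sigma$ is a
slope of $\cF$ at $u$, then $m\sigma$ is a slope of $\cG$ at $(u,\dots,u)$. Hence
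$m\lambda\le L$, that is, $m\le(d+\lambda n)/(1+2\lambda)$. Therefore
\[
 i\le d+m\le d+\frac{d+\lambda n}{1+2\lambda}=2d-2\delta(2d-n).
\]

\smallskip
\textit{Case: $e$ arbitrary.}\newline
By excision and noetherian induction, we may assume that $X$ is integral and
replace it by any dense open subset. Its function field has transcendence degree
at most $e$ over the field generated by the $y_j$. After shrinking $X$ there is
thus a morphism $z\colon X\to\bbA^e$ such that $(y,z)$ is quasi-finite. Let
$d_0\le e$ be the dimension of the closure of $z(X)$. Shrinking again, we may
assume that all fibres of $z$ have dimension at most $d-d_0$.

The first case applies to the fibres of $z$ over closed points. It shows that
$R^jz_!\cV=0$ for $j>2(d-d_0)-2\delta(2d-2d_0-n)$. By the Leray spectral
sequence, $\rH^i_c(X,\cV)=0$ for $i>2d-2\delta(2d-2d_0-n)$. As $d_0\le e$, this
proves the theorem.
\end{proof}

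\subsection{Optimality}
The example below comes from the finite field analogue of the classical product
formula for Bessel functions.

\begin{prop}\label{prop:sharp}
Suppose that $n/2\le d\le n$ and $3\mid 2d-n$. There are a variety $X$ of
dimension $d$ and a quasi-finite morphism $y\colon X\to\bbG_m^n$ for which the sum
in \eqref{eq:Kl} is asymptotic to $|E|^{(4d+n)/6}$.
\end{prop}

\begin{proof}
Write $N=|E|$ and $\kappa(y)=N^{1/2}\Kl(y)$. Orthogonality of characters gives
$\sum_{a\ne0}\kappa(a)^2=N^2-N-1$. So the diagonal $X_1\subset\bbG_m^2$ has sum
asymptotic to $N$.

Let $X_3\subset\bbG_m^3$ be the set of $(a,b,x)$ with $x\ne-1,-b/a$, and put
\[
 y(a,b,x)=\bigl(a,\ b,\ (1+x)(a+b/x)\bigr).
\]
The fibres of $y$ have at most two points. The substitution $u'=xu$ shows that
\[
 \sum_{x\ne0}\ \sum_{u\ne0}\psi_E\bigl((1+x)u+(a+b/x)/u\bigr)=\kappa(a)\kappa(b).
\]
For $x\ne-1,-b/a$ the inner sum is $\kappa(y_3(a,b,x))$. The excluded values of
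$x$ contribute $-2$ if $a\ne b$, and $N-1$ if $a=b$. Multiply by
$\kappa(a)\kappa(b)$ and sum over $a$ and $b$. Using $|\kappa|\le2N^{1/2}$, we get
\[
 \sum_{X_3(E)}\kappa(y_1)\kappa(y_2)\kappa(y_3)=N^4+O(N^3).
\]
So the normalized sum over $X_3$ is asymptotic to $N^{5/2}$. Now take
$X=X_1^{\,n-d}\times X_3^{\,(2d-n)/3}$.
\end{proof}

\begin{rem}
No statement like Theorem \ref{thm:vanishing} holds for a sheaf with finite
geometric monodromy: take $X=(U')^n$, where $U'\to U$ trivializes $\cF$
geometrically. Nor can the hypothesis on the level be dropped from Theorem
\ref{thm:twisted}. Indeed, for $f=x^2$ and $p$ odd, $W_f(1;c)$ is the normalized
Gauss sum of a quadratic form of determinant $(-1)^{n(n-1)/2}$. It is thus the
same number of absolute value $1$ for all squarefree $c$ of degree $n$.
\end{rem}

\section{Estimates over a fixed field}

The implied constant in \eqref{eq:Kl} depends on $X$. In this section we bound it
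by $C^n$ for a class of sums which includes all our applications.

\subsection{The general estimate}
Let $\cF$ be a family of complexity at most $D$. We use the following notation.
\begin{enumerate}[(a)]
\item $\cM_n\subset\bbA^{2n}$ is the open subscheme of pairs of polynomials
$(c,\rho)$ with $c$ monic of degree $n$, $\deg\rho<n$, and $c'\Delta(\rho)$ prime
to $c$.
\item $Z\subseteq\cM_n\times\bbA^N$, where $N\le Dn$, is a closed subscheme of
dimension at most $d$, defined by at most $Dn$ equations of degree at most $D$.
Also $Q$ is a polynomial on $\bbA^{2n+N}$ of degree at most $D$.
\item $\widetilde Z\to Z$ is the $\mathfrak S_n$-torsor of orderings
$(x_1,\dots,x_n)$ of the roots of $c$. We assume that the morphism
$y\colon\widetilde Z\to U^n$ given by $y_j=\rho(x_j)$ has fibres of dimension at
most $e$.
\item $b=d-\delta(2d-2e-n)$.
\end{enumerate}

\begin{prop}\label{prop:master}\leavevmode
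\begin{enumerate}[(a)]
\item If $\cF$ is geometrically irreducible of level at least $\lambda>0$, and
$\phi$ is one of $1,\mu,\Lambda$, then
\[
 \Bigl|\sum_{Z(k)}\phi(c)\,\psi(Q)\,T(c,\rho)\Bigr|\le C(D)^nq^b.
\]
\item If $\cF$ is connected and $\lambda>0$ satisfies \eqref{eq:uniform}, then
\[
 \Bigl|\sum_{Z(k)}\Lambda(c)\,\psi(Q)
 \bigl(T(c,\rho)^s\,\overline{T(c,\rho)}^{\,s'}-M_{s,s'}\bigr)\Bigr|
 \le C(D,s+s')^nq^b.
\]
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{prop:master}}
Let $\Sigma(E)$ be the sum in question formed over $E$. Thus $T$, $\mu$ and
$\Lambda$ are computed in $E[t]$, and $\psi$ is replaced by $\psi_E$. As usual, we
bound separately the size and the number of the Frobenius eigenvalues which occur
in it.

\begin{lem}\label{lem:size}
We have $\Sigma(E)=O(|E|^b)$, with a constant independent of $E$.
\end{lem}

\begin{proof}
Consider (a). The group $\mathfrak S_n$ acts on
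$Q^*\cL_\psi\otimes y^*\cF^{\boxtimes n}$ by permuting the factors, so this sheaf
descends to a sheaf $\cT$ on $Z$, pure of weight zero. Frobenius at an $E$-point
permutes the roots of $c$, with one cycle for each prime $P\mid c$. Its trace on
the factors belonging to that cycle is $t_\cF(E[t]/P,\rho)$. So the trace function
of $\cT$ is $\psi_E(Q)T(c,\rho)$.

As $c$ is squarefree, $\phi(c)$ is a class function of this permutation. Hence
$\Sigma(E)$ is a fixed linear combination of the sums of the trace functions of
the sheaves $\cT\otimes\tau$, where $\tau$ runs through the irreducible
representations of $\mathfrak S_n$. The cohomology $\rH^i_c(Z,\cT\otimes\tau)$ is a
direct summand of
$\rH^i_c(\widetilde Z,Q^*\cL_\psi\otimes y^*\cF^{\boxtimes n})$. It vanishes for
$i>2b$, by Theorem \ref{thm:vanishing}. The trace formula and Theorem
\ref{thm:quoted}(b) give the bound.

For (b), decompose $\cF^{\otimes s}\otimes(\cF^\vee)^{\otimes s'}$ into
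irreducible representations of $G$. The trivial one occurs $M_{s,s'}$ times. Only
prime $c$ contribute, and for these $T(c,\rho)$ is additive in the sheaf. So
$\Sigma(E)$ is a sum of expressions as in (a), one for each non-trivial summand.
The argument for (a) applies to them, since it used only purity, geometric
irreducibility and the level.
\end{proof}

\begin{lem}\label{lem:number}
We can write $\Sigma(E)=\sum_iu_i\gamma_i^{[E:k]}$, where the $\gamma_i$ are
distinct non-zero complex numbers, the $u_i$ are non-zero integers, and
$\sum|u_i|\le C^n$. Here $C$ depends only on $D$ in case \textup{(a)}, and on $D$
and $s+s'$ in case \textup{(b)}.
\end{lem}

\begin{proof}
The implied constants in this proof have the same dependence as $C$. Call
$\sum_{Y(E)}\psi_E(R)$ a \textit{basic sum} if $Y$ is defined over $k$ by $O(n)$
equations in $O(n)$ variables, and these equations and $R$ have degree $O(1)$. By
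the trace formula and Theorem \ref{thm:quoted}(d), the lemma holds for a basic sum
multiplied by a power of $|E|^{1/2}$. We show that $\Sigma(E)$ is an integral
linear combination of such expressions, with coefficients of total size $O(n^2)$.

Put $A=E[t]/c$. By Definition \ref{def:family} and the Chinese remainder theorem,
\begin{equation}\label{eq:open}
 T(c,\rho)=\mu(c)^w|E|^{-nw/2}\sum_{x:\,(\rho,x)\in V(A)}
 \psi_E\bigl(\Tr_{A/E}F(\rho,x)\bigr).
\end{equation}
The complex conjugate is given by the same formula with $-F$. We represent elements
of $A$ by polynomials of degree less than $n$, and take their coefficients as
variables. We then use the following devices.
\begin{enumerate}[(i)]
\item Let $H$ be a polynomial of bounded degree in $c'$ and in boundedly many
elements of $A$. The congruence $H\equiv0\pmod c$ is equivalent to $H=hc$, for a
unique polynomial $h$ of degree $O(n)$. This adds $O(n)$ variables and $O(n)$
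equations of bounded degree, and does not change the sum.
\item An element such as $c'\Delta(\rho)$ is required to be a unit by adjoining its
inverse and using (i).
\item Euler's formula says that $\Tr_{A/E}(u)$ is the coefficient of $t^{n-1}$ in
the remainder of $uc'$ modulo $c$. We adjoin this remainder by (i).
\item For monic $g$ of degree $m\ge1$, the evaluation of Ramanujan's sum gives
\[
 \mu(g)=\sum_{u\in(E[t]/g)^\times}\psi_E(u_{m-1}),
\]
where $u_{m-1}$ is the coefficient of $t^{m-1}$ in $u$. We apply (i) and (ii)
modulo $g$.
\item We have $\Lambda(c)=-\sum_{m=1}^nm\sum_{c=gg_1,\ \deg g=m}\mu(g)$, and
$c=gg_1$ is a system of $n$ equations of degree at most two.
\end{enumerate}
Substitute \eqref{eq:open} for each factor $T$ or $\overline T$ in $\Sigma(E)$,
noting that $\mu(c)^2=1$. Applying (v) at most once and (i)--(iv) a bounded number
of times gives the required expression.
\end{proof}

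\begin{proof}[Proof of Proposition \ref{prop:master}]
By Lemma \ref{lem:size}, the series
\[
 \sum_{m\ge1}\Sigma(\bbF_{q^m})z^m=\sum_i\frac{u_i\gamma_iz}{1-\gamma_iz}
\]
converges for $|z|<q^{-b}$. So $|\gamma_i|\le q^b$ for every $i$, and Lemma
\ref{lem:number} gives $|\Sigma(k)|\le C^nq^b$.
\end{proof}

\section{Applications to twisted multiplicative functions and equidistribution}

To apply Proposition \ref{prop:master} it remains to bound the dimension of
certain fibres and the levels of the classical families.

\subsection{The fibres of the map $x\mapsto a(x_j)/c'(x_j)^r$}

\begin{lem}\label{lem:fibres}
Let $p\nmid r$ and $0\ne a\in k[t]$. On the space of tuples $x\in\bbA^n$ with
distinct entries, put $c=\prod_j(t-x_j)$ and $y_j=a(x_j)/c'(x_j)^r$. The fibres of
$y$ have dimension at most $n/p+\deg a+2$.
\end{lem}

\begin{proof}
It is enough to bound the dimension of the kernel of the differential at a
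geometric point $x$. Write a tangent vector as $(g(x_j))_j$ with $\deg g<n$, and
denote derivatives along it by a dot. Since $c(x_j)=0$ identically, we have
$\dot c+gc'=hc$ for some polynomial $h$. As $\deg\dot c<n$, this $h$ is the quotient
of $gc'$ by $c$. Differentiating the identity in $t$ and evaluating at $x_j$ gives
\[
 \dot c\,'(x_j)+g(x_j)c''(x_j)=(h-g')(x_j)\,c'(x_j).
\]
The left side is the derivative of $c'(x_j)$ along our vector. Hence
\[
 \dot y_j=c'(x_j)^{-r}\,\Phi(g)(x_j),\qquad \Phi(g)=ga'-ra(h-g').
\]
The map $\Phi$ is linear, and the kernel of the differential consists of those $g$
for which $c$ divides $\Phi(g)$. For such $g$ the quotient $\Phi(g)/c$ has degree
less than $\deg a$. So $\ker\Phi$ has codimension at most $\deg a$ in this kernel.

Let $g\in\ker\Phi$ be monic of degree $m\ge1$. Then $h=nt^{m-1}+\cdots$, and the
vanishing of the coefficient of $t^{m+\deg a-1}$ in $\Phi(g)$ gives
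\[
 \deg a\equiv r(n-m)\pmod p .
\]
So the positive degrees of elements of $\ker\Phi$ lie in one residue class modulo
$p$. Hence $\dim\ker\Phi\le n/p+2$.
\end{proof}

\subsection{Levels of the classical families}\label{sec:levels}

\subsubsection{Hyper-Kloosterman sums}\label{sec:Klr}
Let $r\ge2$. The Kloosterman sheaf of rank $r$, normalized to have weight zero, is
a geometrically irreducible family on $\bbG_m$ with $V=\{x_1\cdots x_r=y\}$,
$F=\sum x_i$ and $w=r-1$. Inertia at $0$ acts by a single unipotent Jordan block
\cite[Theorem 4.1.1]{Kat88}. By Lemma \ref{lem:level}(c), the level is at least
$r-1$.

For odd $p$ the family is connected, with $G=\mathrm{Sp}_r$ for even $r$ and
$G=\mathrm{SL}_r$ for odd $r$ \cite[11.1, 11.3]{Kat88}. These groups have simple
Lie algebras, so a non-trivial unipotent element acts non-trivially in every
non-trivial representation. Hence \eqref{eq:uniform} holds with $\lambda=1$.

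\subsubsection{Polynomial phases}
Let $f$ be as in Corollary \ref{cor:classical}(a), of degree $\nu$. For large $p$,
the sums $-|E|^{-1/2}\sum_{x\in E}\psi_E(yf(x))$ are the traces of a geometrically
irreducible lisse sheaf $\cF_f$ on $\bbG_m$, of rank $\nu-1$ and pure of weight
zero \cite[\S5]{KS21}. This is a family whose complexity is bounded in terms of
$\nu$.

\begin{lem}\label{lem:poly}
For all sufficiently large $p$, the sheaf $\cF_f$ has level at least $1/4$.
\end{lem}

\begin{proof}
Write $f=f_0x^\nu(1+u)$, where $u$ is a polynomial in $1/x$ without constant term.
Put $z=x(1+u)^{1/\nu}$, and let $x=\xi(z)=\sum_{m\ge-1}b_mz^{-m}$ be the inverse
series. Let $\epsilon_m\in\mathbb Q$ be the coefficient of $x^{-m-1}$ in
$(1+u)^{m/\nu}$. Computing the residue of $z^m\,dx$ in the two coordinates gives
$\epsilon_m=-mb_m$.

We claim that every non-zero class $s$ modulo $\nu$ contains an integer $m\ge-1$
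with $\epsilon_m\ne0$. The series $\xi(\zeta z)$, for $\zeta^\nu=1$, are the roots
of $f(X)-f_0z^\nu$. By the hypothesis on $f$, the Galois group of this polynomial
over $\bbC(z^\nu)$ is doubly transitive. It therefore acts irreducibly on the
vectors $(e_\zeta)$ with sum zero. The equivariant map
$(e_\zeta)\mapsto\sum e_\zeta\xi(\zeta z)$ is non-zero on these vectors, since the
roots are distinct, and so it is injective. Taking $e_\zeta=\zeta^s$ gives
$\sum_{m\equiv s}b_mz^{-m}\ne0$, which proves the claim.

Fix one such $m$ in each class. Let $p$ be large, take $m\equiv-p\pmod\nu$, and put
$j=(p+m)/\nu$. Since $j\equiv m/\nu\pmod p$, the coefficient of $x^{p-1}$ in
$f^j=f_0^jx^{p+m}(1+u)^j$ is congruent to $f_0^j\epsilon_m$ modulo $p$. It is thus
non-zero modulo $p$. As $\deg f^j<2(p-1)$, we get $\sum_{x\in\bbF_p}f(x)^j\ne0$ in
$\bbF_p$. Let $j_0\le j<p-1$ be the least exponent with this property.

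Put $\varpi=\psi_{\bbF_p}(1)-1$, so that $v(\varpi)=1/(p-1)$. Representing each
$f(x)$ by an integer in $[0,p-1]$, we have
\[
 \sum_{x\in\bbF_p}\psi_{\bbF_p}(f(x))
 =\sum_{i=0}^{p-1}\varpi^i\sum_{x\in\bbF_p}\binom{f(x)}{i}.
\]
The inner sum is divisible by $p$ for $i<j_0$, and is prime to $p$ for $i=j_0$. So
the left side has valuation $j_0/(p-1)$. Hence $\cF_f$ has an eigenvalue $\gamma$
at the $\bbF_p$-point $y=1$ with $v(\gamma)\le j/(p-1)-1/2$. The eigenvalues at
$y=-1$ are the complex conjugates of those at $y=1$, and so they include
$\gamma^{-1}$. The level is therefore at least $1-2j/(p-1)$. This tends to
$1-2/\nu\ge1/3$ as $p\to\infty$.
\end{proof}

\subsection{Proofs of the results of \S2}

\subsubsection{Proof of Theorems \ref{thm:twisted} and \ref{thm:moments}}
\begin{proof}
If $n<\deg a$, both estimates follow from the trivial bound $|T|\le D^n$. Suppose
that $n\ge\deg a$. Let $Z$ be the scheme of triples $(c,\rho,h)$ with
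$(c,\rho)\in\cM_n$, $\deg h\le rn$ and
\[
 \rho\,(c')^r-a=hc .
\]
The numbers of variables and of equations are $O_r(n)$, and the equations have
degree at most $r+1$. Both $\rho$ and $h$ are determined by $c$, so $\dim Z\le n$.
By Lemma \ref{lem:fibres} we may take $e=\lfloor n/p\rfloor+\deg a+2$. The two
estimates now follow from the two parts of Proposition \ref{prop:master}, with
$Q=0$.

For squarefree $c$, the residue theorem gives
$\be(u/c)=\psi(\Tr_{(k[t]/c)/k}(u/c'))$. So by \eqref{eq:open}, for the two
families of \S\ref{sec:levels} respectively,
\begin{equation}\label{eq:dictionary}
 \Kl_r(a;c)=\mu(c)^{r-1}\,T\bigl(c,a/(c')^r\bigr),\qquad
 W_f(a;c)=\mu(c)\,T(c,a/c').
\end{equation}
The last assertion of Theorem \ref{thm:moments} follows from this and
\S\ref{sec:Klr}.
\end{proof}

\subsubsection{Proof of Corollary \ref{cor:classical}}
\begin{proof}
On squarefree polynomials, multiplication by $\mu$ permutes $1,\mu,\Lambda$ up to
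sign. So by \eqref{eq:dictionary}, Theorem \ref{thm:twisted} applies to both sums.

In (a) we take $\lambda=1/4$, by Lemma \ref{lem:poly}, so that $\delta=1/12$. We
have $Cq^{-(1-2/p)/12}\le q^{-1/13}$ once $p$ is large. In (b) we take $\lambda=1$,
so that $\delta=1/6$ and $\delta(1-2/p)\ge1/18$. We have $Cq^{-1/18}\le q^{-1/19}$
once $q$ is large.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:sets}}
\begin{proof}
For (a), write $\bbF_{q^n}=k[t]/c_0$. After a linear change of coordinates, $Y$ is a
set of residues modulo $c_0$. Let $Z=\cM_n\cap(\{c_0\}\times Y)$. A polynomial of
degree less than $n$ is determined by its values at the roots of $c_0$, so $e=0$.
Now apply Proposition \ref{prop:master}(a) with $\phi=1$.

For (b), write the Weierstrass equation as $H(y,x_1,x_2)=0$, with $y$ in place of
$t$. Let $\cF$ be the first cohomology of this elliptic curve over
$U=\{\Delta\ne0\}$, normalized to have weight zero. Counting points shows that $\cF$
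is a family of exponential sums, with $V=\{x_3x_4=1\}$, $F=x_3H$ and $w=3$. It is
connected, with $G=\mathrm{SL}_2$ \cite[3.5.5]{Del80}. Some fibre is ordinary, and
there the slopes are $\pm1/2$. Hence $\mathrm{Sym}^m\cF$ has level at least $m$, and
\eqref{eq:uniform} holds with $\lambda=1$.

Let $Z\subset\cM_n$ be defined by $c\in Y$ and $\rho\equiv t\pmod c$. Then
$y_j=x_j$, so $e=0$ and $b=(4d+n)/6$. Also $T(P,t)=2\cos\theta_P$. The function
$\sin((s+1)\theta)/\sin\theta$ is a polynomial of degree $s$ in $2\cos\theta$ with
mean zero on $\mathrm{SU}(2)$. It is therefore a linear combination of the
functions $(2\cos\theta)^m-M_{m,0}$ with $m\le s$, and Proposition
\ref{prop:master}(b) gives the result.
\end{proof}

\end{document}
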